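\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Higher Kazhdan projections, nonpositive curvature and the Singer conjecture in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the first $\ell_2$-Betti number of a closed nonpositively curved manifold of dimension at least $4$ is zero. The proof applies to all closed aspherical manifolds of these dimensions with combable fundamental group. In dimension $4$ this establishes the Singer conjecture and the inequality $\chi\ge|\sigma|$ for such manifolds, and determines the $K$-theory classes of their higher Kazhdan projections.
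\end{abstract}

The higher Kazhdan projections of Li, Nowak and Pooya \cite{LNP} turn $\ell_2$-Betti numbers into traces of $K$-theory classes. If the Laplacian of a group $G$ in degree $k$ has a spectral gap, then the projection $p_k$ onto its kernel is a matrix over $C^*_r(G)$, of trace $\beta^k_{(2)}(G)$. They proposed to look for irrational values of this trace, which would contradict the Baum-Connes conjecture. Kernel projections of irrational trace have since been constructed \cite{OpenAI,Yu}, over groups with an infinite locally finite normal subgroup.

For fundamental groups of closed aspherical manifolds one expects the opposite behavior. The Singer conjecture predicts that their $\ell_2$-Betti numbers vanish outside the middle dimension. At most one higher Kazhdan projection would then be non-zero, as happens for the K\"ahler hyperbolic manifolds discussed in \cite{LNP}. The conjecture was first raised for nonpositively curved manifolds \cite{Dodziuk}, and as far as we know it has remained open in degree one even for negatively curved $4$-manifolds. The purpose of this paper is to settle that degree.

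Recall that the combable groups include the CAT(0) groups, the hyperbolic groups and the automatic groups; the definition is given in Section~\ref{sec:examples}.

\begin{theorem}\label{thm:main}
Let $M$ be a closed aspherical manifold of dimension $n\ge4$ such that $G=\pi_1(M)$ is combable. For instance, $M$ can be any closed Riemannian manifold of nonpositive sectional curvature, or any closed locally CAT(0) manifold, of dimension $n\ge 4$. Then
$$\beta^1_{(2)}(G)=\beta^{n-1}_{(2)}(G)=0.$$
\end{theorem}

In dimension $4$ this is the whole conjecture.

\begin{corollary}\label{cor:four}
Let $M$ be a closed aspherical $4$-manifold such that $G=\pi_1(M)$ is combable.
\begin{enumerate}
\item $\beta^k_{(2)}(G)=0$ for $k\ne2$, and $\beta^2_{(2)}(G)=\chi(M)$. In particular $\chi(M)\ge0$.
\item If $M$ is oriented then $\chi(M)\ge|\sigma(M)|$.
\item If the Laplacians of $G$ have spectral gaps in all degrees, then $p_k=0$ for $k\neq2$ and $[p_2]=\chi(M)[1]$ in $K_0(C^*_r(G))$.
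\end{enumerate}
\end{corollary}

The Singer conjecture was previously known for locally symmetric spaces, under pinching assumptions on the curvature \cite{DX,JX}, for K\"ahler manifolds which are K\"ahler hyperbolic or nonpositively curved \cite{GromovK,CX,JZ}, and in dimension $3$ by \cite{LL} and geometrization. We refer to \cite[Chapter 11]{Luck} for a survey. The closest result in dimension $4$ is the theorem of Davis and Okun \cite{DO} on right-angled Coxeter groups, extended by Okun and Schreve \cite{OS} to groups with suitable hierarchies. The inequality $\chi\ge0$ is classical for Riemannian $4$-manifolds of nonpositive curvature, but the Gauss-Bonnet argument behind it does not apply to singular metrics. Note also that Anderson \cite{Anderson} found Hadamard manifolds of pinched negative curvature with $L_2$-harmonic forms outside the middle dimension. A proof therefore has to use the cocompact action.

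Theorem~\ref{thm:main} follows from a statement about groups. We say that $G$ has \emph{subquadratic cofilling} if finitely supported integral $2$-cocycles of norm $L$ have finitely supported primitives of norm $O(L^\alpha)$, for some $\alpha<2$ (see Definition~\ref{def:cofilling}).

\begin{theorem}\label{thm:group}
Let $G$ be a finitely presented, torsion-free, one-ended group with subquadratic cofilling. Then $\beta^1_{(2)}(G)=0$.
\end{theorem}

The idea is as follows. The product of two $\ell_2$-functions is summable, so a generic level set of a function of finite energy has finite length in any metric with square-summable edge lengths. Cofilling lets us close up a single end of such a level set. This gives a cut of the group that reaches infinity at one point only. Two such cuts cannot cross, so they assemble into an $\mathbb R$-tree. The action on this tree forces $G$ to split over a cyclic group, which cofilling forbids.

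Several ingredients have a history. Our boundary is a variant of Floyd's \cite{Floyd}. For hyperbolic groups, the quotients of the boundary defined by functions of finite energy were studied by Gromov \cite{GromovA} and by Bourdon and Kleiner \cite{BK}. The passage from a tree-like boundary to a splitting comes from the solution of the cut point conjecture by Bowditch, Levitt and Swarup \cite{Bowditch,Levitt,Swarup}. The estimate in Proposition~\ref{prop:walls} is an iteration in the style of De Giorgi.

\tableofcontents

\section{Cofilling}

\subsection{Cochains}\label{sec:cochains}
Let $G$ be finitely presented, torsion-free and one-ended. Let $X$ be a simply connected $2$-dimensional simplicial complex with a free cocompact $G$-action, and let $V$ be its vertex set. We orient the simplices and write $|\omega|$ for the $\ell_1$-norm of a chain or cochain. For $A\subseteq V$ we denote by $\delta A$ the set of edges with exactly one endpoint in $A$, that is, the support of $d\one_A$.

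We will use two facts without further comment. Since $X$ is simply connected, every integral $1$-cocycle is $d\psi$ for some $\psi:V\to\mathbb Z$. Since $X$ is one-ended, if $d\psi$ is finitely supported then $\psi$ is constant outside a finite set. In particular, a finitely supported $1$-cocycle has a finitely supported primitive, and $\delta A$ is infinite whenever $A$ and $V\setminus A$ are.

A \emph{sheet} of a set of edges is a class of the equivalence relation on that set generated by lying in a common triangle. A sheet is a connected subgraph. The restriction of a $1$-cocycle to a sheet of its support is again a cocycle.

\begin{definition}\label{def:cofilling}
The group $G$ has subquadratic cofilling if, for some such $X$, there are $K\ge1$ and $1\le\alpha<2$ with the following property. For every integral $1$-cochain $\omega$ with $d\omega$ finitely supported, there is a finitely supported integral $1$-cochain $\omega'$ with
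$$d\omega'=d\omega,\qquad |\omega'|\le K|d\omega|^\alpha.$$
\end{definition}

\begin{lemma}\label{lem:nosplit}
If $G$ has subquadratic cofilling then it does not split non-trivially over a trivial or infinite cyclic subgroup.
\end{lemma}

\begin{proof}
Suppose that $G$ splits over $C$. Map $V$ equivariantly to the vertices of the Bass-Serre tree. Let $A$ be the preimage of one side of an edge with stabilizer $C$. Then $A$ is $C$-invariant and $\delta A$ is a finite union of $C$-orbits. Both sides of the edge are unbounded, so neither $A$ nor $V\setminus A$ is a finite union of $C$-orbits. For trivial $C$ this contradicts one-endedness.

Let $C=\langle g\rangle$ be infinite. Write $d\one_A=\sum_{j\in\mathbb Z}g^j\omega_0$ with $\omega_0$ finitely supported, and put $\omega=\sum_{j\ge0}g^j\omega_0$. Then
$$d\omega=\sum_{j\ge0}g^jd\omega_0=-\sum_{j<0}g^jd\omega_0$$
is finitely supported. Take $\omega'$ as in Definition~\ref{def:cofilling}. The cochain $(1-g)(\omega-\omega')=\omega_0-\omega'+g\omega'$ is a finitely supported cocycle, so it equals $d\psi$ with $\psi$ finitely supported. Summing its translates gives $d\big(\sum_jg^j\psi\big)=d\one_A$. Thus $\one_A$ is constant outside finitely many $C$-orbits, a contradiction.
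\end{proof}

\subsection{Examples: aspherical manifolds}\label{sec:examples}
A finitely generated group $G$ is \emph{combable} if there are a constant $\lambda$ and paths $c_g:\mathbb N\to G$, $g\in G$, with the following properties in the word metric. Each $c_g$ starts at $1$, has steps of length at most $\lambda$, and equals $g$ from time $\lambda|g|$ on. Moreover, the distance from $c_g(j)$ to $c_h(j)$ is at most $\lambda|g^{-1}h|$ for all $g,h,j$. This property passes to subgroups of finite index.

The next lemma is a weak form of the isoperimetric inequalities of Gromov \cite{GromovF} and Wenger \cite{Wenger}. We include their argument in the combinatorial form that we need.

\begin{lemma}\label{lem:filling}
Let $G$ be combable and let $Y$ be the universal cover of a finite simplicial $K(G,1)$. For $m\ge2$, every integral $m$-cycle $z$ in $Y$ bounds an integral chain of norm $O(|z|^{5/3})$.
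\end{lemma}

\begin{proof}
Distances are measured in the $1$-skeleton, and constants depend only on $Y$ and the combing. We first recall the cone inequality (cf.\ \cite[Chapter 10]{Epstein}): for $k\ge1$, a $k$-cycle $y$ whose support has diameter at most $R$, where $R\ge1$, bounds a chain of norm $O(R|y|)$. Indeed, the combing gives a sequence of $O(R)$ uniformly coarsely Lipschitz self-maps of the vertex set. The first is constant, consecutive ones are uniformly close, and the last is uniformly close to the identity on $\supp y$. Since $Y$ is contractible and cocompact, these maps extend, by induction over the skeleta, to chain maps such that consecutive ones are joined by chain homotopies of uniformly bounded norm. The sum of the homotopies fills $y$.

Applying this to the components of $\supp y$, we see that $y=\partial w$ with $|w|\le C|y|^2$. After discarding the components of $\supp w$ that miss $\supp y$, we may assume that $\supp w$ lies within distance $|w|$ of $\supp y$.

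Now let $L=|z|$ and $R=\lceil L^{2/3}\rceil$; we may assume that $R\ge 4$. Let $x$ be a vertex in a component of $\supp z$ of diameter greater than $2R+2$. Let $z_r$ be the part of $z$ carried by the simplices with a vertex within distance $r$ of $x$. For integers $r\in[R/2,R]$ we have
$$|z_r|\ge R/4,\qquad |\partial z_r|\le(m+1)\big(|z_{r+1}|-|z_r|\big).$$
Suppose that $C|\partial z_r|^2\le R/8$ for some such $x$ and $r$. As $m-1\ge1$, we can write $\partial z_r=\partial w$ with $|w|\le R/8\le|z_r|/2$. The cycle $z_r-w$ has diameter $O(R)$, so it bounds a chain of norm $O(R|z_r|)$. Subtracting it from $z$ lowers the norm by at least $|z_r|/2$. We repeat this step, with $R$ fixed, for as long as possible. The total cost is $O(RL)$.

For the remaining cycle and every $x$ as above, the displayed inequality gives $|z_{R+1}|\ge cR^{3/2}\ge cL$ with a constant $c>0$. Hence a component of large diameter contains at most $1/c$ vertices that are pairwise more than $2R+4$ apart. So all components have diameter $O(R)$, and the cone inequality fills them at total cost $O(RL)$.
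\end{proof}

\begin{proposition}\label{prop:manifold}
Let $M$ be a closed oriented aspherical manifold of dimension $n\ge4$ such that $G=\pi_1(M)$ is combable. Then $G$ is finitely presented, torsion-free and one-ended, and it has subquadratic cofilling.
\end{proposition}

\begin{proof}
The manifold $M$ is homotopy equivalent to a finite simplicial complex. Let $Y$ be the universal cover of this complex and $X$ the $2$-skeleton of $Y$. Then $G$ is finitely presented and torsion-free. Poincar\'e duality gives $\mathbb ZG$-chain homotopy equivalences
$$P:C^*_c(Y)\to C_{n-*}(Y),\qquad P':C_{n-*}(Y)\to C^*_c(Y),$$
with $1-P'P=dh+hd$. In particular $H^1_c(Y)=0$, so $G$ is one-ended.

The maps $P,P',h$ are homomorphisms between finitely generated free $\mathbb ZG$-modules, so they are bounded for the $\ell_1$-norm. If $d\omega$ is finitely supported, then $Pd\omega$ is a cycle of dimension $n-2\ge2$. By Lemma~\ref{lem:filling} it equals $\partial w$ with $|w|=O(|d\omega|^{5/3})$. For the appropriate sign, $\omega'=\pm P'w+hd\omega$ is the required cochain.
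\end{proof}

\section{Walls}\label{sec:walls}

From here until the proof of Theorem~\ref{thm:group} is complete, we assume that $G$ satisfies its hypotheses and that $\beta^1_{(2)}(G)>0$. We fix $X$, $K$ and $\alpha$ as in Definition~\ref{def:cofilling}.

\subsection{The boundary}
There is a non-zero harmonic $\ell_2$-cochain of degree $1$ on $X$. It has the form $df$, where $f:V\to\mathbb R$ is a non-constant harmonic function. Choose $0<\theta<1$ so that $w(g)=\theta^{|g|}$ is summable over $G$. For an edge $e$ put
$$\rho(e)=\sum_{g\in G}w(g)\,\rho_0(g^{-1}e),$$
where $\rho_0$ is the sum of the pointwise absolute value of $df$ and the indicator function of a finite set of edges meeting every orbit. Then
$$\rho>0,\qquad \rho\in\ell_2,\qquad \rho(e)\ge|df(e)|,\qquad \rho(ge)\le\theta^{-|g|}\rho(e).$$

Let $\dist$ be the path metric on $V$ in which the edge $e$ has length $\rho(e)$. The word \emph{Lipschitz} will refer to this metric. Thus $f$ is Lipschitz, and $dF\in\ell_2$ for every Lipschitz function $F$. Let $\overline V$ be the completion of $V$, and put $\partial V=\overline V\setminus V$. Vertices are isolated in $\overline V$, and $G$ acts on $\overline V$ by bi-Lipschitz maps. For each $\epsilon>0$ only finitely many edges have length at least $\epsilon$.

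Let $a\in\partial V$ and $r>0$. There are infinitely many vertices within distance $r$ of $a$, and any two of them are joined by an edge path that stays within distance $3r$ of $a$. Consequently, if $\psi:V\to\mathbb Z$ and the edges of $\supp d\psi$ do not accumulate at $a$, then $\psi$ is constant near $a$. We call this constant $\psi(a)$. When $\psi=\one_A$ we write $a\in A$ or $a\notin A$ accordingly.

\subsection{Level sets}
For $F:V\to\mathbb R$ let $\Sigma_t(F)=\delta\{F>t\}$. An edge $e$ belongs to $\Sigma_t(F)$ for a set of $t$ of measure $|dF(e)|$.

\begin{lemma}\label{lem:level}
Let $F$ be Lipschitz.
\begin{enumerate}
\item For almost every $t$, the total length of $\Sigma_t(F)$ is finite.
\item Let $x$ and $y$ lie in infinite components of the subgraphs spanned by $\{F\le t\}$ and $\{F>t\}$, respectively, and let $P$ be an edge path from $x$ to $y$. Then $\Sigma_t(F)$ has an infinite sheet $Q$ containing an edge of $P$, such that the restriction of $d\one_{\{F>t\}}$ to $Q$ equals $d\psi$ with $\psi(x)\neq\psi(y)$.
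\end{enumerate}
\end{lemma}

\begin{proof}
The integral over $t$ of the total length is $\sum_e\rho(e)|dF(e)|<\infty$. This proves the first claim.

The cocycle $d\one_{\{F>t\}}$ has sum $1$ along $P$, so its restriction to some sheet $Q$ has non-zero sum along $P$. A primitive $\psi$ of this restriction takes different constant values on the two given infinite components. Hence $Q$ is infinite.
\end{proof}

By the maximum principle, the second part applies to $f$ whenever $f(x)<t<f(y)$. For almost every such $t$ the sheet $Q$ contains a ray of finite length, which converges to a point of $\partial V$ where $f=t$. Therefore $\partial V$ has more than one point.

\subsection{Existence of walls}

\begin{definition}
A wall is a subset $A\subseteq V$ such that $\delta A$ is infinite and converges to a point $\xi(A)\in\partial V$. This means that each neighborhood of $\xi(A)$ contains all but finitely many edges of $\delta A$.
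\end{definition}

Complements, translates and finite modifications of walls are walls. If $A$ is a wall and $a\in\partial V$ is different from $\xi(A)$, then either $a\in A$ or $a\notin A$ in the sense defined above.

\begin{proposition}\label{prop:walls}
For distinct $a,b\in\partial V$ there is a wall $A$ with $\xi(A)\ne a,b$ such that $a\in A$ and $b\notin A$.
\end{proposition}

\begin{proof}
\emph{Step 1: choosing an end of a level set.}
Let $F=\dist(a,\cdot)$, and choose $0<s<\dist(a,b)$ so that $\Sigma_s(F)$ has finite total length. Its edges accumulate only at points where $F=s$. Lemma~\ref{lem:level}, applied with $x$ near $a$ and $y$ near $b$, gives an infinite sheet $Q$ on which $d\one_{\{F>s\}}$ restricts to a cocycle $\omega=d\psi$ with $\psi(a)\ne\psi(b)$.

Suppose that $U\subseteq Q$ and that the restriction $\omega_U$ of $\omega$ to $U$ has finitely supported coboundary. By cofilling there is $\psi_U:V\to\mathbb Z$ such that $d\psi_U-\omega_U$ is finitely supported. This function is unique up to a constant and a finitely supported function, so the integer
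$$m(U)=\psi_U(b)-\psi_U(a)$$
is well defined. It is additive on disjoint unions, it vanishes on finite sets, and $m(Q)\ne0$.

Exhaust $Q$ by an increasing sequence of non-empty finite sets $Q_k$. Each $Q\setminus Q_k$ has finitely many sheets, and $m$ is defined on each of them. By additivity we can choose sheets $U_k$ of $Q\setminus Q_k$ with $U_{k+1}\subseteq U_k$ and $m(U_k)\ne0$. They are infinite and connected, and their total lengths tend to zero. So there is a point $\xi\in\partial V$ with $F(\xi)=s$, and there are numbers $\epsilon_k\to0$, such that $U_k$ lies within distance $\epsilon_k$ of $\xi$. In particular $\xi\ne a,b$.

Put $A_k=\{x:\psi_{U_k}(x)=\psi_{U_k}(a)\}$. Then $a\in A_k$, $b\notin A_k$, and all but finitely many edges of $\delta A_k$ lie within distance $\epsilon_k$ of $\xi$.

\medskip
\emph{Step 2: a uniform bound.}
Let $H=\dist(\xi,\cdot)$. Modify $A_k$ by a finite set so as to minimize the number of edges of $\delta A_k$ whose endpoints both have $H>\epsilon_k$. The properties from Step 1 are preserved. Fix $k$. For $t\ge\epsilon_k$ let $\eta_t$ be the restriction of $d\one_{A_k}$ to the edges whose endpoints both have $H>t$. Then $v(t)=|\eta_t|$ is finite and non-increasing. We claim that
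\begin{equation}\label{eq:min}
v(t)\le K|d\eta_t|^\alpha.
\end{equation}
Take $\eta'$ with $d\eta'=d\eta_t$ and $|\eta'|\le K|d\eta_t|^\alpha$. Write $\eta_t-\eta'=d\varphi$ with $\varphi$ finitely supported. The set $\{\one_{A_k}-\varphi\ge1\}$ is a finite modification of $A_k$, and its edge boundary is contained in $(\delta A_k\setminus\supp\eta_t)\cup\supp\eta'$. Minimality gives $v(t)\le|\eta'|$, which is \eqref{eq:min}.

The cochain $d\eta_t$ takes values in $\{0,\pm1\}$. It is non-zero only on triangles which contain an edge $e\in\supp\eta_t$ and whose third vertex has $H\le t$. For a given $e$ and a given triangle, this happens for a set of $t$ of measure at most $\hat\rho(e)$, where $\hat\rho(e)$ is the sum of the perimeters of the triangles containing $e$. As $\hat\rho\in\ell_2$, the Cauchy-Schwarz inequality gives
$$\int_{t}^{t'}|d\eta_r|\,dr\le D\,v(t)^{1/2}\qquad(\epsilon_k\le t<t'),$$
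where $D$ depends only on $X$ and $\rho$. Together with \eqref{eq:min} this yields
\begin{equation}\label{eq:iterate}
v(t')\le K\left(\frac{D}{t'-t}\right)^{\alpha}v(t)^{\alpha/2}.
\end{equation}

Fix $\epsilon>0$ and suppose that $\epsilon_k<\epsilon/4$. Put $t_j=\frac\epsilon4(1+2^{-j})$ and $\kappa=\alpha/2<1$. By \eqref{eq:iterate},
$$v(t_j)\le C_\epsilon4^j\,v(t_{j+1})^\kappa$$
for a constant $C_\epsilon\ge1$ independent of $k$. Since $v(t_j)\le v(\epsilon/4)<\infty$ for all $j$, iteration gives
$$v(\epsilon/2)\le N_\epsilon:=\prod_{j\ge0}(C_\epsilon4^j)^{\kappa^j}<\infty.$$
This bound does not depend on $k$.

\medskip
\emph{Step 3: passing to the limit.}
Let $e\in\delta A_k$ have $H>\epsilon$ at both endpoints, and let $S$ be its sheet in $\supp\eta_{\epsilon/2}$. Some triangle containing an edge of $S$ has a vertex with $H\le\epsilon/2$. Otherwise the restriction of $d\one_{A_k}$ to $S$ would be a finitely supported cocycle, and removing it as in Step 2 would contradict minimality.

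Thus a path of at most $N_\epsilon+1$ edges leads from $e$ to $\{H\le\epsilon/2\}$. One of its edges has length at least $\epsilon/(2N_\epsilon+2)$. There are only finitely many edges of such length, so $e$ belongs to a finite set that does not depend on $k$. Adding to this set all edges of length at least $\epsilon$, we obtain a finite set $E_\epsilon$ such that
\begin{equation}\label{eq:local}
\text{for large $k$, every edge of $\delta A_k\setminus E_\epsilon$ lies within distance $2\epsilon$ of $\xi$.}
\end{equation}

Let $A$ be the pointwise limit of a subsequence of $(A_k)$. It satisfies \eqref{eq:local} for every $\epsilon>0$. Applying \eqref{eq:local} with one small $\epsilon$, we find neighborhoods of $a$ and $b$, independent of $k$, on which $\one_{A_k}$ is constant for all large $k$. Hence $a\in A$ and $b\notin A$. It follows that $\delta A$ is infinite, so $A$ is a wall with $\xi(A)=\xi$.
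\end{proof}

\subsection{Walls do not cross}
The \emph{corners} of two sets $A,B\subseteq V$ are the four intersections of $A$ or $V\setminus A$ with $B$ or $V\setminus B$.

\begin{lemma}\label{lem:cross}
Let $A,B$ be walls with $\xi(A)\ne\xi(B)$. If $\xi(A)\notin B$ and $\xi(B)\notin A$, then $A\cap B$ is finite. In any case, one of the corners of $A$ and $B$ is finite.
\end{lemma}

\begin{proof}
An edge of $\delta(A\cap B)$ either lies in $\delta A$ and has an endpoint in $B$, or lies in $\delta B$ and has an endpoint in $A$. There are finitely many edges of each kind. Since $V\setminus A$ is infinite, $A\cap B$ is finite. The last claim follows by passing to complements.
\end{proof}

\begin{lemma}\label{lem:chain}
There are walls $A_r$, indexed by the dyadic rationals $r\in[0,1]$, whose points $\xi_r=\xi(A_r)$ are pairwise distinct, and such that for $r<r'$
$$A_r\subseteq A_{r'},\qquad \xi_r\in A_{r'},\qquad \xi_{r'}\notin A_r.$$
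\end{lemma}

\begin{proof}
Two applications of Proposition~\ref{prop:walls} give walls $A_0,A_1$ with distinct points. After passing to complements we have $\xi_0\in A_1$ and $\xi_1\notin A_0$. Then $A_0\setminus A_1$ is finite by Lemma~\ref{lem:cross}, and we remove it from $A_0$.

Let $r<r'$ be consecutive among the indices treated so far. Choose a wall $B$ with $\xi(B)\neq\xi_r,\xi_{r'}$ such that $\xi_r\in B$ and $\xi_{r'}\notin B$. If $\xi(B)\in A_r$, then Lemma~\ref{lem:cross} shows that $V\setminus(A_r\cup B)$ is finite. This is impossible, since that set contains all vertices near $\xi_{r'}$. So $\xi(B)\notin A_r$, and symmetrically $\xi(B)\in A_{r'}$.

By Lemma~\ref{lem:cross} again, $A_r\setminus B$ and $B\setminus A_{r'}$ are finite. We assign the wall $(B\cup A_r)\cap A_{r'}$, a finite modification of $B$, to the midpoint of $r$ and $r'$. The conditions involving the other indices follow from the inclusions.
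\end{proof}

\section{The tree}

\subsection{Construction}
Define $u:V\to[0,1]$ by $u(x)=\inf\big(\{r:x\in A_r\}\cup\{1\}\big)$. Then $u(x)<r$ implies $x\in A_r$, and $u(x)>r$ implies $x\notin A_r$. For $r\ne r'$ the set $\delta A_r\cap\delta A_{r'}$ is finite. Hence, for each $\epsilon>0$, only finitely many edges have $|du(e)|\ge\epsilon$.

Equip $[0,1]^G$ with the shift action and with the metric
$$\varrho(z,z')=\sum_{g\in G}w(g)\,|z_g-z'_g|,$$
which induces the product topology. The map $\Psi:V\to[0,1]^G$, $\Psi(x)_g=u(g^{-1}x)$, is equivariant. Let $\overline T$ be the set of limits of sequences $\Psi(x_i)$, where $x_i$ leaves every finite set. This is a compact $G$-invariant set. It has more than one point, since $u$ tends to $0$ at $\xi_0$ and to $1$ at $\xi_1$.

\begin{proposition}\label{prop:tree}
The space $(\overline T,\varrho)$ is an $\mathbb R$-tree, and each coordinate is monotone along each of its arcs.
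\end{proposition}

\begin{proof}
The $\varrho$-distance between the images of the endpoints of an edge tends to zero as the edge leaves finite sets. A partition of $\overline T$ into two non-empty closed sets would therefore give a partition of $V$ into two infinite sets with finitely many edges between them. So $\overline T$ is connected.

We claim that for $g,h\in G$ and $t,t'\in(0,1)$ one of the four sets
$$\{z\in\overline T:\ \pm(z_g-t)>0,\ \pm(z_h-t')>0\}$$
is empty. If not, choose a point in each. The strict inequalities at these four points persist when $t,t'$ are replaced by nearby dyadic numbers $r,r'$. As the points $\xi_r$ are distinct, we can arrange that $g\xi_r\ne h\xi_{r'}$. Then all four corners of $gA_r$ and $hA_{r'}$ are infinite, contrary to Lemma~\ref{lem:cross}.

The distance $\varrho(z,z')$ is the measure of the set of pairs $(g,t)$ with $t$ between $z_g$ and $z'_g$, for the measure $w(g)\,dt$. Fix four points of $\overline T$. Almost every $(g,t)$ partitions them into two classes. By the claim, at most one of the three partitions into two pairs occurs. Consequently, among the three sums
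$$\varrho(z^1,z^2)+\varrho(z^3,z^4),\quad \varrho(z^1,z^3)+\varrho(z^2,z^4),\quad \varrho(z^1,z^4)+\varrho(z^2,z^3)$$
the two largest are equal. Thus $\overline T$ is $0$-hyperbolic. A connected $0$-hyperbolic metric space is an $\mathbb R$-tree \cite[Chapter 2]{Chiswell}.

Along an arc the triangle inequality for $\varrho$ is an equality. It is then an equality in each coordinate, which gives monotonicity.
\end{proof}

Let $T\subseteq\overline T$ be the set of interior points of arcs. It is a non-empty $\mathbb R$-tree, on which $G$ acts by homeomorphisms.

\subsection{Slabs}
All arcs below are compact and non-degenerate. Let $I=[x,y]$ be an oriented arc in $\overline T$. Choose $g$ with $x_g\ne y_g$, and dyadic numbers $r<r'$ strictly between $x_g$ and $y_g$. We call the pair
$$(B,B')=\begin{cases}(gA_r,\ gA_{r'})&\text{if }x_g<y_g,\\ (V\setminus gA_{r'},\ V\setminus gA_r)&\text{if }x_g>y_g\end{cases}$$
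a \emph{slab across $I$}. Note that $B\subseteq B'$. The pair $(hB,hB')$ is a slab across $hI$, and $(V\setminus B',V\setminus B)$ is a slab across the reverse of $I$.

Each of the sets $B$ and $V\setminus B'$ contains all vertices near some point of $\partial V$, so it spans a subgraph with an infinite component. Moreover, these two sets are at positive distance. Indeed, a very short path between them would contain very short edges of $\delta B$ and of $\delta B'$, and these are close to the distinct points $\xi(B)$ and $\xi(B')$. Hence there is a Lipschitz function $V\to[0,1]$ equal to $0$ on $B$ and to $1$ outside $B'$. We call it a \emph{slab function}.

We write $I\prec J$ if the oriented arcs $I$ and $J$ have disjoint interiors and lie, in this order and with the induced orientations, on a common oriented arc.

\begin{lemma}\label{lem:order}
Let $I\prec J$, and let $(B,B')$ and $(C,C')$ be slabs across $I$ and $J$. Then $B'\setminus C$ is finite.
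\end{lemma}

\begin{proof}
Moving the dyadic parameter of $C$ slightly, so that $C$ becomes smaller, we may assume that $\xi(B')\ne\xi(C)$. Let $I=[x^0,x^1]$ and $J=[x^2,x^3]$. By monotonicity of the coordinates, sequences of vertices whose images converge to $x^0$, $x^1$ and $x^3$ lie eventually in $B'\cap C$, in $C\setminus B'$ and in $V\setminus(B'\cup C)$, respectively. These three corners are infinite, so the fourth is finite by Lemma~\ref{lem:cross}.
\end{proof}

Fix a base vertex $o$. The next lemma is where the group action interacts with finiteness of energy.

\begin{lemma}\label{lem:mixing}
Let $I,J$ be oriented arcs. Let $(C,C')$ be a slab across $J$, and let $H\ge0$ be a Lipschitz function vanishing on $C$. If $g_i\in G$ are distinct and $g_iI\prec J$ for all $i$, then $H(g_io)\to0$.
\end{lemma}

\begin{proof}
Choose a slab $(B,B')$ across $I$ and a slab function $F$ for it. Let $P$ be an edge path from an infinite component of $B$ to an infinite component of $V\setminus B'$. If the claim fails, then along a subsequence $H(g_io)>2\epsilon$ for some $\epsilon>0$. Since $dH\in\ell_2$, we have $H>\epsilon$ on $g_iP$ for large $i$.

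Let $0<t<1$. By Lemma~\ref{lem:level}, $\Sigma_t(F)$ has an infinite sheet $Q$ containing an edge of $P$. Every edge of $Q$ has an endpoint in $B'$, and $g_iB'\setminus C$ is finite by Lemma~\ref{lem:order}. So the connected graph $g_iQ$ contains a vertex with $H=0$ as well as a vertex with $H>\epsilon$. It therefore contains an edge of $\Sigma_s(H)$ for every $0<s<\epsilon$. Integrating over $s$ and $t$ we obtain
$$\sum_e|dF(e)|\,|dH(g_ie)|\ge\int_0^1\!\int_0^\epsilon\#\big(g_i\Sigma_t(F)\cap\Sigma_s(H)\big)\,ds\,dt\ge\epsilon.$$
The left side is a matrix coefficient of a multiple of the regular representation, so it tends to zero. This is a contradiction.
\end{proof}

An action on an $\mathbb R$-tree by homeomorphisms is \emph{non-nesting} if no group element maps an arc onto a proper subset of itself.

\begin{proposition}\label{prop:action}
The action of $G$ on $T$ is non-nesting and has no global fixed point. No non-trivial element fixes an arc pointwise.
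\end{proposition}

\begin{proof}
We first show that for any oriented arcs $I,J,I'$,
\begin{equation}\label{eq:finite}
\text{only finitely many $g\in G$ satisfy $gI\prec J\prec gI'$.}
\end{equation}
Suppose that $g_1,g_2,\dots$ are distinct elements with this property, and let $H$ be the slab function of a slab across $J$. Lemma~\ref{lem:mixing} gives $H(g_io)\to0$. Applied to the reverses of $I'$ and $J$, with the function $1-H$, it gives $H(g_io)\to1$. This proves \eqref{eq:finite}.

If $g$ fixes an arc pointwise, divide the arc into three consecutive subarcs. By \eqref{eq:finite} the element $g$ has finite order, so $g=1$.

Suppose that $g$ maps an arc $L\subseteq T$ onto a proper subset of itself. After replacing $g$ by $g^2$, it preserves the orientation of $L$ and moves some endpoint $y$. The points $g^iy$ converge monotonically to a fixed point $z\in L$. As $z\in T$, there is an arc $I=[x,z]$ that meets $[z,y]$ only in $z$. Put $J=[z,gy]$ and $I'=[gy,y]$. Then $gJ\subseteq J$, so for all $i\ge0$ the arc $J$ is contained in $g^{-i}J$. It follows that $g^{-i}I\prec J\prec g^{-i}I'$ for all $i\ge 0$. By \eqref{eq:finite} we get $g=1$, a contradiction.

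Finally, suppose that $G$ fixes $z\in T$. Choose arcs $I_1=[x^1,z]$ and $I_2=[x^2,z]$ meeting only in $z$, and an arc $J=[z,y]$. For every $g$, at least one of $gI_1$ and $gI_2$ meets $J$ only in $z$, and so precedes $J$. Let $H$ be the slab function of a slab across $J$. By Lemma~\ref{lem:mixing}, $H(go)\to0$ as $g$ leaves finite subsets of $G$. Since the action on $X$ is cocompact and $dH\in\ell_2$, the function $H$ tends to zero outside finite subsets of $V$. But $H=1$ on an infinite set.
\end{proof}

\subsection{Proofs of the main results}
We use two theorems about actions on $\mathbb R$-trees. The second is the special case of Rips' theory for trivial arc stabilizers.

\begin{theorem}[Levitt {\cite[Theorem 1]{Levitt}}]\label{thm:levitt}
Let a finitely presented group have a non-nesting action by homeomorphisms on an $\mathbb R$-tree $T$, with no global fixed point. Then it has an isometric action on an $\mathbb R$-tree $T_0$, with no global fixed point, such that every subgroup fixing an arc of $T_0$ fixes an arc of $T$.
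\end{theorem}

\begin{theorem}[Rips, Bestvina-Feighn {\cite[Theorem 9.5]{BF}}]\label{thm:rips}
Let a finitely presented group act isometrically on an $\mathbb R$-tree, with no global fixed point and with trivial pointwise stabilizers of arcs. Then the group either splits non-trivially over a cyclic subgroup or embeds in the isometry group of the line.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
Suppose that $\beta^1_{(2)}(G)>0$. By Proposition~\ref{prop:action} and Theorem~\ref{thm:levitt}, the group $G$ satisfies the hypotheses of Theorem~\ref{thm:rips}. It is not a subgroup of the isometry group of the line, since infinite amenable groups have vanishing $\ell_2$-Betti numbers. So $G$ splits over a cyclic subgroup, which is trivial or infinite because $G$ is torsion-free. This contradicts Lemma~\ref{lem:nosplit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
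Since $\ell_2$-Betti numbers are multiplicative under finite covers, we may assume that $M$ is oriented. Proposition~\ref{prop:manifold} and Theorem~\ref{thm:group} give $\beta^1_{(2)}(G)=0$. Poincar\'e duality gives $\beta^{n-1}_{(2)}(G)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:four}]
As $G$ is infinite, $\beta^0_{(2)}(G)=\beta^4_{(2)}(G)=0$. The first claim then follows from Theorem~\ref{thm:main} and the formula $\chi(M)=\sum_k(-1)^k\beta^k_{(2)}(G)$.

By the $L_2$-signature theorem (\cite{Atiyah}, and \cite{LS} for topological manifolds), $\sigma(M)$ is the $L_2$-signature of the universal cover. The absolute value of the latter is at most $\beta^2_{(2)}(G)=\chi(M)$.

For the last claim, fix a finite $K(G,1)$ with $c_k$ cells of dimension $k$. The canonical trace is faithful and takes the value $\beta^k_{(2)}(G)$ on $p_k$, so $p_k=0$ for $k\ne2$. The spectral gaps give an orthogonal decomposition $1=p_k+e_k^++e_k^-$ in $\mathbb M_{c_k}(C^*_r(G))$, where $e_k^+$ and $e_k^-$ are the support projections of $d_k^*d_k$ and $d_{k-1}d_{k-1}^*$. The polar decomposition of $d_k$ exists over $C^*_r(G)$ and shows that $[e_k^+]=[e_{k+1}^-]$. Therefore
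$$[p_2]=\sum_k(-1)^k[p_k]=\sum_k(-1)^kc_k[1]=\chi(M)[1].\qedhere$$
\end{proof}

\section{Final remarks}

\begin{question}\label{q}
Does every finitely presented, torsion-free, one-ended group with $H^2(G,\mathbb ZG)=0$ have $\beta^1_{(2)}(G)=0$?
\end{question}

A positive answer would give the Singer conjecture for all closed aspherical $4$-manifolds. We have not proved this. The bound on the size of primitives enters our argument only in Step 2 of Proposition~\ref{prop:walls}. Everywhere else it is enough that finitely supported primitives exist. Some condition in degree $2$ is necessary, as surface groups show.

\begin{remark}[Poincar\'e duality groups]\normalfont
Proposition~\ref{prop:manifold} uses only that $G$ is a Poincar\'e duality group of dimension $n$ with a finite classifying space, and that $(n-2)$-cycles have fillings of subquadratic size. So Theorem~\ref{thm:main} also holds for nonpositively curved piecewise Euclidean closed homology manifolds of dimension at least $4$. For $n=3$ the filling condition holds when $G$ is hyperbolic, because the Dehn function is then linear. Hence all $\ell_2$-Betti numbers of a hyperbolic Poincar\'e duality group of dimension $3$ vanish.
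\end{remark}

\begin{remark}[The Baum-Connes assembly map]\normalfont
The groups in Corollary~\ref{cor:four} have integral $\ell_2$-Betti numbers, so the trace criterion of \cite[Proposition 1]{LNP} cannot apply to them in any degree. When all the spectral gaps are present, the classes of their higher Kazhdan projections are multiples of $[1]$ and lie in the image of the assembly map. No case of the Baum-Connes conjecture is used to obtain this.
\end{remark}

\end{document}
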